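\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cor}{cor}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Chow groups of abelian threefolds of $p$-rank one]{Infinite $p$-Torsion in the Chow Groups of Abelian Threefolds of $p$-Rank One}
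\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C25, 14F22, 14G17, 14K10}
\keywords{Chow groups, Griffiths group, Ceresa cycle, Brauer group, positive characteristic}

\begin{document}

\begin{abstract}
Let $p$ be odd and let $A$ be a separably polarised abelian threefold of positive $p$-rank over $\overline{\F}_p$. We prove that $\CH^2(A)$ has infinite $p$-torsion, and is infinite modulo $p$, exactly when the $p$-rank is one. The cycles are Ceresa cycles, detected by a one-parameter family of Brauer classes.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective variety over $k=\overline{\F}_p$. The torsion of $\CH^2(X)$ is governed by strong finiteness theorems. For a prime $\ell\neq p$, the group $\CH^2(X)[\ell]$ is finite by Merkurjev and Suslin \cite{MS82}. At the prime $p$, the same follows from the work of Gros and Suwa \cite{GS88} provided that $X$ is \emph{Hodge--Witt}, meaning that all the groups $H^j(X,W\Omega^i_X)$ are finitely generated over $W(k)$. This leaves the problem of deciding for which of the remaining varieties finiteness holds.

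An abelian threefold is Hodge--Witt if and only if its $p$-rank is at least two \cite{Ill83}. The generic case outside the range of Gros and Suwa is therefore the four-dimensional stratum of $p$-rank one in the moduli space $\mathcal A_3$. We show that finiteness fails at every point of this stratum. Below, $\Griff^2$ is the group of homologically trivial cycles of codimension two modulo algebraic equivalence.

\begin{theorem}\label{thm: intro1}
Let $p$ be odd and let $A$ be an abelian threefold over $\overline{\F}_p$ of positive $p$-rank, with a polarisation of degree prime to $p$. The following are equivalent:
\begin{enumerate}
\item $A$ has $p$-rank one;
\item $\CH^2(A)/p$ is infinite;
\item $\CH^2(A)[p]$ is infinite;
\item $\Griff^2(A)[p]$ is infinite.
\end{enumerate}
\end{theorem}

There are simple abelian threefolds of $p$-rank one \cite{LO74}, so condition (1) does not require a supersingular factor. The implication (1)$\Rightarrow$(2) holds over every algebraically closed field of characteristic $p$ (Corollary \ref{cor: any field}). We prove nothing about $p=2$, about $p$-rank zero, or about threefolds with only inseparable polarisations.

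The cycles we use come from Ceresa cycles $c(D)=[D]-[-1]_*[D]$ on Jacobians of curves $D$ of genus three. Our obstruction to their triviality varies algebraically along each \emph{central leaf}, that is, each locus in $\mathcal A_3$ on which the quasi-polarised $p$-divisible group is geometrically constant. It therefore gives a Zariski open condition.

\begin{theorem}\label{thm: intro2}
Let $p$ be odd. Every central leaf of $p$-rank one in $\mathcal A_3$ has a dense open subset all of whose $\overline{\F}_p$-points are Jacobians of curves $D$ for which $c(D)$ is not divisible by $p$. In particular these Ceresa cycles are not algebraically equivalent to zero.
\end{theorem}

Let us compare these statements with earlier work. In characteristic zero, $\CH^2(A)/\ell$ is infinite for various abelian threefolds $A$, by theorems of Schoen \cite{Sch02}, Totaro \cite{Tot16} and Scavia \cite{Sca23}, among others. Over $\overline{\F}_p$ this cannot happen for $\ell\ne p$: by Soul\'e \cite{Sou84} numerically trivial one-cycles on $A$ are torsion, and \cite{MS82} applies. Over a fixed finite field, the whole torsion subgroup of $\CH^2$ is finite \cite{CTSS83}. The phenomenon in Theorem \ref{thm: intro1} is thus confined to the prime $p$ and needs cycles with unbounded fields of definition. Supersingular abelian varieties are the subject of \cite{GJ02,Gre22}, whose results we do not use.

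Several ingredients have precedents. Producing many cycles from the Ceresa cycle by isogenies is an idea of Nori \cite{Nor89}. Buhler, Schoen and Top \cite{BST97} detected cycles coming from bielliptic curves of genus three by $\ell$-adic Abel--Jacobi maps over finite fields. Families of Brauer classes parametrised by the affine line go back to Artin \cite{Art74}; for abelian varieties see \cite{GSY25}. Valloni \cite{Val24} evaluates all members of such a family simultaneously in order to study Brauer--Manin sets, and we apply the same principle to one-cycles. Bragg and Lieblich \cite{BL22} use $H^2(\OO)$ to show that such families survive inseparable base change on elliptic surfaces, and Proposition \ref{prop: survival} is an argument of that kind.

\subsection*{Plan of the article and proofs}
In Section \ref{sec: invariant} we start from a family of $\mu_p$-gerbes on an abelian variety $A$, parametrised by $\A^1$, and a homomorphism $A[p]\to\Z/p$. To these we attach a homomorphism
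\[
\theta\colon \CH_1(A)/p\longrightarrow H^1(\A^1_k,\Z/p)
\]
(Proposition \ref{prop: invariant}). Its target is infinite because the affine line has infinitely many Artin--Schreier covers.

In Section \ref{sec: threefolds} we take $A$ of $p$-rank one. The local-local part of $A[p]$ supplies the gerbes and the \'etale part supplies the map to $\Z/p$. Evaluating $\theta$ on a curve inside its own Jacobian gives a function on a cover of the central leaf of $A$. The main step is to prove that this function takes infinitely many values, which we do on a pencil of curves in a supersingular abelian surface (Proposition \ref{prop: pencil values}). By the density of Hecke orbits \cite{DvH}, it then takes infinitely many values on the Jacobians that are isogenous to $A$ with degree prime to $p$.

\section{Families of Brauer classes and one-cycles}\label{sec: invariant}
After fixing notation, we explain how a family of gerbes on a curve yields an Artin--Schreier cover of the parameter space. We then show that this construction respects rational equivalence.

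\subsection{Conventions and notation}
\begin{enumerate}
\item Throughout, $p$ is an odd prime, $k=\overline{\F}_p$ and $\A^1=\Spec k[t]$. We put $\Lambda=H^1(\A^1,\Z/p)$.
\item Cohomology with coefficients in a group scheme is fppf cohomology, and $\Br(X)=H^2(X,\mathbb G_m)$.
\item A \emph{curve over $T$} is a smooth projective morphism $\mathcal D\to T$ with geometrically connected fibres of dimension one that admits a section. Its Jacobian is denoted by $J$.
\item For a morphism $h$ from a curve to an abelian variety $A$, we write $h_*\colon J\to A$ for the induced homomorphism.
\item The Kummer maps are denoted by $\delta\colon\Pic(X)\to H^2(X,\mu_p)$ and, for an abelian scheme $A/T$, by $\kappa\colon A(T)\to H^1(T,A[p])$.
\item For a line bundle $L$ on an abelian variety $B$, we write $\varphi_L\colon B\to B^\vee$ for the associated homomorphism.
\end{enumerate}
Over an algebraically closed field, algebraically trivial cycles form a divisible group. Hence translations of an abelian variety $A$ act trivially on $\CH_1(A)/p$, and isogenies of degree prime to $p$ induce isomorphisms on these groups.

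\subsection{From gerbes on curves to Artin--Schreier covers}
We first record how elements of $\Lambda$ vary in families.

\begin{lemma}\label{lem: AS}
Let $Y$ be an integral $k$-variety, let $\Omega$ be an algebraic closure of $k(Y)$, and let $\Theta\in H^1(Y\times\A^1,\Z/p)$. Suppose that $\Theta_y\in\Lambda$ takes finitely many values as $y$ runs through a Zariski dense subset of $Y(k)$. Then there is $\theta_0\in\Lambda$ such that $\Theta_y=\theta_0$ for all $y\in Y(k)$, and $\Theta$ and $\theta_0$ have the same pullback to $\A^1_\Omega$.
\end{lemma}

\begin{proof}
Some value $\theta_0$ is taken on a dense set. After subtracting it we may assume $\theta_0=0$, and we may also assume $Y=\Spec R$. By Artin--Schreier theory $\Theta$ is represented by a polynomial in $R[t]$. Over the perfection of $R$ we can replace $ct^{pi}$ by $c^{1/p}t^i$, and so reach a representative
\[
c_0+\sum_{i>0,\ p\nmid i}c_it^i .
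\]
Its class at a geometric point of $Y$ is zero if and only if all $c_i$ with $i>0$ vanish there. These coefficients vanish on a dense set, so they are zero.
\end{proof}

\begin{lemma}\label{lem: local triviality}
Let $T$ be a smooth connected scheme of finite type over $k$ or over a finite field, and let $f\colon\mathcal D\to T$ be a curve. If $a\in H^2(\mathcal D,\mu_p)$ vanishes on one geometric fibre, then it vanishes fppf-locally on $T$.
\end{lemma}

\begin{proof}
The Brauer group of a curve over a strict henselisation of $T$ is zero. This follows from \cite[Theorem 1.8]{CTOP02} and Tsen's theorem, since on such a scheme every Brauer class comes from an Azumaya algebra by Gabber's theorem. So \'etale-locally on $T$ we have $a=\delta(M)$ for a line bundle $M$.

The fibre degree of $M$ modulo $p$ depends only on $a$ and is locally constant on $T$. It vanishes at one point, hence everywhere. Using the section, we may take $M$ of degree zero. Since $[p]\colon J\to J$ is faithfully flat, $M$ is a $p$-th power fppf-locally on $T$.
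\end{proof}

For any curve $f\colon \mathcal D\to T$ we have $R^1f_*\mu_p=J[p]$. If $a\in H^2(\mathcal D,\mu_p)$ vanishes fppf-locally on $T$, the Leray spectral sequence therefore gives a class
\[
\tau(a)\in H^1(T,J[p]).
\]
It is the sheaf on $T$ of isomorphism classes of trivialisations of the gerbe $a$. It has the following properties.
\begin{enumerate}
\item[(a)] The formation of $\tau(a)$ commutes with base change on $T$.
\item[(b)] If $\tau(a)=0$, then $a$ comes from $H^2(T,\mu_p)$.
\item[(c)] If $M$ has degree zero, then $\tau(\delta(M))=\kappa(M)$, because $\delta(M)$ is the gerbe of $p$-th roots of $M$.
\end{enumerate}

\subsection{An invariant of one-cycles}
Let $A$ be an abelian variety of dimension $g$ over $k$. Fix a homomorphism $\varepsilon\colon A[p]\to\Z/p$ and a class $a\in H^2(A\times\A^1,\mu_p)$ that vanishes on $A\times\{0\}$. For a morphism $h\colon D\to A$ from a curve over $k$, Lemma \ref{lem: local triviality} applies to $h^*a$ on $D\times\A^1\to\A^1$. Pushing out along $\varepsilon\circ h_*\colon J[p]\to\Z/p$, we define
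\[
\theta(h)=(\varepsilon\circ h_*)\bigl(\tau(h^*a)\bigr)\in\Lambda .
\]

We shall use the \'etale sheaves $\nu(j)=\Omega^j_{\log}$ of logarithmic forms on smooth varieties over a perfect field. One has $\nu(0)=\Z/p$ and $H^2(X,\mu_p)=H^1(X,\nu(1))$. By \cite[Chapitre II]{Gro85}, a proper morphism $h\colon Z\to X$ of smooth varieties with $c=\dim X-\dim Z$ induces Gysin maps
\[
h_*\colon H^i(Z,\nu(j))\longrightarrow H^{i+c}(X,\nu(j+c)).
\]
They are functorial and satisfy the projection formula. The class $h_*(1)$ is the image of $h_*[Z]$ under a homomorphism $\mathrm{cl}\colon\CH^c(X)\to H^c(X,\nu(c))$, which equals $\delta$ for $c=1$.

\begin{proposition}\label{prop: invariant}
There is a homomorphism $\theta\colon\CH_1(A)/p\to\Lambda$ such that $\theta(h_*[D])=\theta(h)$ for every $h\colon D\to A$.
\end{proposition}

\begin{proof}
Since $p\Lambda=0$, it is enough to show that a relation $\sum n_ih_{i*}[D_i]=0$ in $\CH_1(A)$ implies $\sum n_i\theta(h_i)=0$. Choose a finite field $\F_q$ over which all the data and the relation are defined, and over which each $D_i$ has a point. Then each $\theta(h_i)$ is defined as a torsor on $\A^1_{\F_q}$. By the Chebotarev density theorem, it suffices to show that $\sum n_i\theta(h_i)$ has trivial fibre over every $t\in\F$, for every finite extension $\F/\F_q$.

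Let $h\colon D\to A$ be one of the $h_i$, considered over $\F$, and let $a_t\in H^1(A,\nu(1))$ be the specialisation of $a$. As $\Br(D)=0$, we have $h^*a_t=\delta(M)$ for a divisor $M=\sum m_xx$. By Lemma \ref{lem: local triviality} its degree is divisible by $p$, so we may take it to be zero. By (a) and (c), the fibre of $\theta(h)$ over $t$ is $\varepsilon\kappa(h_*M)\in H^1(\F,\Z/p)$.

Let $\chi\in H^1(A,\Z/p)$ be the pushout along $\varepsilon$ of the torsor $[p]\colon A\to A$. Its value at a point $y$ is $\varepsilon\kappa(y)$. Let $\pi\colon A\to\Spec\F$ be the structure morphism. Since $\kappa$ commutes with corestriction,
\begin{align*}
\varepsilon\kappa(h_*M)&=\sum_x m_x\cor_{\F(x)/\F}\chi(h(x))\\
&=(\pi\circ h)_*\bigl(h^*a_t\cup h^*\chi\bigr)
=\pi_*\bigl(\mathrm{cl}(h_*[D])\cup a_t\cup\chi\bigr).
\end{align*}
The last expression is an additive function of $h_*[D]\in\CH_1(A)$, which gives the required vanishing.
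\end{proof}

\section{Abelian threefolds of $p$-rank one}\label{sec: threefolds}
Let $A$ be a principally polarised abelian threefold of $p$-rank one over $k$. Its $p$-divisible group is an orthogonal product
\[
A[p^\infty]=H\times(\mu_{p^\infty}\times\Q_p/\Z_p),
\]
where $H$ is supersingular of height four, with a principal quasi-polarisation $\lambda_H$. The second factor has a unique principal quasi-polarisation up to isomorphism, so $(H,\lambda_H)$ determines the central leaf of $A$. We put $G=H[p]$.

We first construct a family of gerbes out of $G$. Next we find a pencil of curves whose Jacobians lie on the leaf of $A$, and show that $\theta$ varies in it. The theorems of the introduction are deduced at the end.

\subsection{A family of Heisenberg groups}

\begin{lemma}\label{lem: Heisenberg}
There is a central extension of group schemes over $\A^1$,
\[
1\to\mu_p\to\mathcal G\to G\times\A^1\to1,
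\]
which splits at $t=0$ and has non-trivial commutator pairing. Moreover, the automorphism $-1$ of $G$ lifts to an automorphism of $\mathcal G$ that is the identity on $\mu_p$.
\end{lemma}

\begin{proof}
We claim that for some $N\in\{\alpha_p,\alpha_{p^2}\}$ there are surjections $u\colon G\to N$ and $v\colon G\to N^D$ with different kernels, where $N^D$ is the Cartier dual. Let $\mathbb M$ be the contravariant Dieudonn\'e module of $G$, whose submodules correspond to quotients of $G$. The operators $F$ and $V$ are nilpotent, and $F\mathbb M=\ker V$ and $V\mathbb M=\ker F$ have dimension two.

If $F\mathbb M=V\mathbb M$, this submodule gives a quotient $\alpha_p\times\alpha_p$, and we take the two projections. Otherwise $F\neq0$ on $F\mathbb M$ and $V\neq0$ on $V\mathbb M$. These submodules then give quotients $\alpha_{p^2}$ and $\alpha_{p^2}^D$, which are not isomorphic. This proves the claim.

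Scalars act on $N\subset\mathbb G_a$, so Cartier duality defines a bilinear pairing over $\A^1$,
\[
\beta_t(x,y)=\langle t\cdot u(x),v(y)\rangle\in\mu_p .
\]
Let $\mathcal G$ be the central extension with cocycle $\beta$. It splits at $t=0$, and $-1$ lifts because $\beta_t(-x,-y)=\beta_t(x,y)$. The left and right kernels of $\beta_1$ are $\ker u\neq\ker v$. So $\beta_1$ is not symmetric, and the commutator $\beta_t(x,y)\beta_t(y,x)^{-1}$ is non-trivial.
\end{proof}

We fix $\mathcal G$ from now on. Let $B$ be an abelian variety with a homomorphism $\rho\colon B[p]\to G$. Pushing out $[p]\colon B\to B$ along $\rho$ gives a $G$-torsor on $B$. The gerbe of its liftings to a $\mathcal G$-torsor is a class
\[
a_\rho\in H^2(B\times\A^1,\mu_p)
\]
which vanishes at $t=0$. It is invariant under translations, because $B(k)$ is divisible. For a homomorphism $\phi\colon B'\to B$ we have $\phi^*a_\rho=a_{\rho\phi}$, and Lemma \ref{lem: Heisenberg} gives $a_{-\rho}=a_\rho$.

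\begin{definition}
Let $A'$ be an abelian threefold with $A'[p^\infty]\cong A[p^\infty]$. A \emph{marking} of $A'$ is a pair
\[
\rho\colon A'[p]\to G,\qquad\varepsilon\colon A'[p]\to\Z/p,
\]
where $\varepsilon\ne0$ and $\rho$ is the restriction of a homomorphism $A'[p^\infty]\to H$ that is an isomorphism on the local-local part. We denote by $\theta_{\rho,\varepsilon}\colon\CH_1(A')/p\to\Lambda$ the map attached to $a_\rho$ and $\varepsilon$ by Proposition \ref{prop: invariant}. If $A'$ is the Jacobian of a curve $D$, we write $\theta(D,\rho,\varepsilon)=\theta_{\rho,\varepsilon}([D])$.
\end{definition}

Each $A'$ has finitely many markings, since $\End(H)/p$ is finite. If $\phi\colon J\to A$ is an isogeny of degree prime to $p$, composition with $\phi$ is a bijection between the markings of $A$ and those of $J$. The definitions give $\theta_{\rho,\varepsilon}(\phi_*[D])=\theta(D,\rho\phi,\varepsilon\phi)$. Replacing $\phi$ by $-\phi$ preserves the gerbe and changes the sign of $\varepsilon\phi$. Therefore
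\begin{equation}\label{eq: Ceresa}
\theta_{\rho,\varepsilon}(\phi_*c(D))=2\,\theta(D,\rho\phi,\varepsilon\phi).
\end{equation}

\subsection{A pencil of curves of genus three}
We use polarisations of type $(1,2)$, which Barth studied over $\mathbb C$ in \cite{Bar87}. The facts we need in characteristic $p$ are proved in the next two lemmas.

\begin{lemma}\label{lem: surface}
There is an abelian surface $B$ with an ample line bundle $L$ such that $L^2=4$, $(B[p^\infty],2\varphi_L)\cong(H,\lambda_H)$, and no elliptic curve $E\subset B$ has $L\cdot E=1$.
\end{lemma}

\begin{proof}
Let $E_0$ be a supersingular elliptic curve. Up to isogeny, quasi-polarisations of $E_0^2[p^\infty]$ are non-degenerate hermitian forms over the quaternion division algebra over $\Q_p$. Such forms are classified by their rank. So there is a quasi-isogeny $E_0^2[p^\infty]\to H$ matching the product polarisation with $\frac12\lambda_H$. It defines a principally polarised abelian surface $(B_0,L_0)$ with quasi-polarised $p$-divisible group $(H,\frac12\lambda_H)$.

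Let $B\to B_0$ be an isogeny of degree two and let $L$ be the pullback of $L_0$. The first two conditions hold. An elliptic curve of $L$-degree one maps isomorphically onto one of $L_0$-degree one. If $B_0$ contains such a curve, then $(B_0,L_0)$ is a product of two elliptic curves, and up to translation the factors are the only curves of degree one. In that case we choose the double cover to be non-trivial on both factors.
\end{proof}

Fix such a pair $(B,L)$ and identify $B[p]$ with $G$. We have $h^0(L)=2$. Let $S\subset B\times\PP^1$ be the total space of the pencil $|L|$.

\begin{lemma}\label{lem: pencil}
The following hold.
\begin{enumerate}
\item The surface $S$ is smooth and $S\to\PP^1$ has a section. All fibres are reduced with at most nodes, and the general one is smooth of genus three.
\item Let $\iota\colon D\to B$ be a smooth member. Then its Jacobian $J$ has $p$-rank at most one. If the $p$-rank is one, then $J$ lies on the central leaf of $A$, and $(\iota_*,\varepsilon)$ is a marking for every non-zero $\varepsilon\colon J[p]\to\Z/p$.
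\end{enumerate}
\end{lemma}

\begin{proof}
Let $\iota\colon D\to B$ be the normalisation of an integral member, and put $j=\iota^*\circ\varphi_L\colon B\to J$. The endomorphism $\iota_*j$ sends $x$ to the sum of the zero-cycle $L\cdot(t_x^*L-L)$. By Matsusaka's formula \cite{Mat59} it is multiplication by $-L^2/2$, so
\begin{equation}\label{eq: Matsusaka}
\iota_*\circ j=-2 .
\end{equation}

(1) Members of $|L|$ have arithmetic genus three. If an integral member is singular, then $D$ has genus two, because $J$ surjects onto $B$. So there is a single singular point, which is a node or a cusp. Taking degrees in \eqref{eq: Matsusaka} gives $4\deg(\iota_*)^2=16$. Thus $\iota_*$ has degree two and is \'etale. Hence $\iota$ is unramified and the singular point is a node.

Now consider a member that is not integral. An integral curve $Z\subset B$ with $Z^2=0$ is elliptic, so $L\cdot Z\ge2$. One with $Z^2\geq2$ has $L\cdot Z\ge3$ by the Hodge index theorem. As $L^2=4$, our member is a sum $Z_1+Z_2$ of two elliptic curves with $Z_1\cdot Z_2=2$. They meet transversally, since up to translation $Z_1\times Z_2\to B$ is an isogeny of degree two.

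An elliptic curve on $B$ does not move in a linear system, so this description also shows that $|L|$ has no fixed component. The base scheme has length four and is stable under translation by $\ker\varphi_L$, which is \'etale of order four. It therefore consists of four reduced points, and $S$ is their blow-up. The exceptional curves are sections. Since $S$ is regular and the fibres are nodal, the general fibre is smooth.

(2) By \eqref{eq: Matsusaka}, the principal polarisation of $J$ pulls back along $j$ to $2\varphi_L$. So $j$ identifies $(H,\lambda_H)$ with an orthogonal direct factor of $J[p^\infty]$, on which $\iota_*$ is an isomorphism. The complementary factor has height two and dimension one. All the assertions follow.
\end{proof}

\subsection{Variation of the invariant in the pencil}
Let $a=a_{\mathrm{id}}\in H^2(B\times\A^1,\mu_p)$. Let $\Omega$ be an algebraic closure of $k(\PP^1)$, and let $D_\Omega$ be the geometric generic fibre of $S\to\PP^1$. The next result says that no base change of the pencil, separable or not, kills the family $a$.

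\begin{proposition}\label{prop: survival}
Let $T\to\A^1$ be a finite surjective morphism, with $T$ smooth and connected. Then the pullback of $a$ to $D_\Omega\times_kT$ is non-zero.
\end{proposition}

\begin{proof}
Suppose that it is zero. Then it is already zero on $D_K\times_kT$ for a finite extension $K$ of $k(\PP^1)$. Let $C$ be the curve over $k$ with function field $K$, and put $W_0=S\times_{\PP^1}C$. By Lemma \ref{lem: pencil}, the singularities of $W_0$ have local equations $xy=s^m$, so they are rational. Hence the minimal resolution $W$ satisfies $H^i(W,\OO)=H^i(W_0,\OO)$.

The surface $W_0\subset B\times C$ is the zero scheme of a section of $L\boxtimes N$, with $N$ ample on $C$. The K\"unneth formula gives $H^i(B\times C,L^{-1}\boxtimes N^{-1})=0$ for $i\le2$. Therefore
\[
H^i(B\times C,\OO)\longrightarrow H^i(W,\OO)
\]
is bijective for $i=1$ and injective for $i=2$. The case $i=1$ shows that $\Pic^0_{B\times C}\to\Pic^0_W$ has finite kernel. So $\dim\Pic^0_W\geq h^1(W,\OO)$, and the Picard scheme of $W$ is smooth. The case $i=2$ shows that $H^2(B,\OO)\to H^2(W,\OO)$ is injective.

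Let $\alpha\in\Br(B\times T)$ be the image of $a$. Its pullback to the regular integral scheme $W\times T$ vanishes at the generic point, and so it is zero. Choose $o\in T$ above $t=0$ and put $R_n=\OO_{T,o}/\mathfrak m^{n+1}$. For $X=B$ and $X=W$ there are compatible exact sequences
\[
\Pic(X_{R_n})\to\Pic(X_{R_{n-1}})\to H^2(X,\OO)\to\Br(X_{R_n})\to\Br(X_{R_{n-1}}).
\]
The first arrow is surjective, since both Picard schemes are smooth. So the kernel of the last arrow is $H^2(X,\OO)$. Now $\alpha$ vanishes on $B_{R_0}$ and on every $W_{R_n}$. By induction and the injectivity on $H^2(\OO)$, it vanishes on every $B_{R_n}$.

Fix $R=R_n$, and let $\mathcal G'$ be the pushout of $\mathcal G_R$ along $\mu_p\subset\mathbb G_m$. The vanishing of $\alpha$ on $B_R$ means that the $G$-torsor $[p]\colon B_R\to B_R$ lifts to a $\mathcal G'$-torsor. Such a lift is a line bundle $M$ on $B_R$ with an action of $\mathcal G'$ that covers the translation action of $G_R$, and in which $\mathbb G_m$ acts by scalars. Thus $\mathcal G'$ is a subgroup of the theta group of $M$, and its commutator is the restriction of the commutator pairing $e^M$.

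Write $M=M_0\otimes Q$, where $M_0$ is pulled back from $B$ and $Q\in B^\vee(R)$. The theta group of $Q$ is a commutative extension of $B_R$ by $\mathbb G_m$, so $e^M=e^{M_0}$. Hence the commutator of $\mathcal G_R$ is constant, equal to its value at the closed point. That value is trivial, because $\mathcal G$ splits at $t=0$. This holds for every $n$, and $k[t]\to\varprojlim R_n$ is injective. So the commutator of $\mathcal G$ is trivial, contradicting Lemma \ref{lem: Heisenberg}.
\end{proof}

\begin{proposition}\label{prop: pencil values}
The general member of $|L|$ has $p$-rank one. The invariant $\theta(D,\rho,\varepsilon)$ takes infinitely many values as $D$ runs through the smooth members of $p$-rank one and $(\rho,\varepsilon)$ through their markings.
\end{proposition}

\begin{proof}
Let $U\subset\PP^1$ be a dense open subset over which the fibres are smooth of constant $p$-rank $r\in\{0,1\}$. Over $U$, the group scheme $J[p]$ is an extension of an \'etale group scheme of order $p^r$ by an infinitesimal one. Pulling back $a$ and applying Lemma \ref{lem: local triviality}, we get a class $\tau(a)\in H^1(U\times\A^1,J[p])$.

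Suppose that the proposition fails. We claim that there is a connected finite \'etale cover $T_0\to\A^1$ such that, on $(T_0)_\Omega$, the class $\tau(a)$ is induced from a torsor under the identity component of $J_\Omega[p]$. If $r=0$, we take $T_0=\A^1$.

If $r=1$, choose a connected finite \'etale cover $Y\to U$ over which there is a map $\varepsilon\colon J[p]\to\Z/p$ trivialising the \'etale quotient. The class $\Theta=\varepsilon(\tau(a))$ on $Y\times\A^1$ satisfies $\Theta_y=\theta(D_y,\iota_*,\varepsilon_y)$. By assumption it takes finitely many values. By Lemma \ref{lem: AS}, its pullback to $\A^1_\Omega$ comes from some $\theta_0\in\Lambda$. Any $T_0$ that kills $\theta_0$ has the claimed property.

A torsor under an infinitesimal group scheme is a finite universal homeomorphism, so it has a section over the perfection of the base. Since $\Omega$ is perfect, $\tau(a)$ therefore vanishes on $T_\Omega$, where $T\to T_0$ is a sufficiently high power of the relative Frobenius over $k$. Moreover $H^2(T_\Omega,\mu_p)=0$, because $T_\Omega$ is smooth and affine of dimension one over an algebraically closed field, and so has divisible Picard group and trivial Brauer group. By property (b) of $\tau$, the class $a$ vanishes on $D_\Omega\times_kT$. This contradicts Proposition \ref{prop: survival}.
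\end{proof}

\subsection{Applications to Chow groups}
We add a symplectic level structure of level at least three and prime to $p$, so that $\mathcal M_3$ and $\mathcal A_3$ are fine moduli spaces. Let $\mathcal C\subset\mathcal A_3$ be the central leaf of $A$, and let $\mathcal C^\circ\subset\mathcal C$ be the locus of Jacobians of smooth curves. We use the following known results.
\begin{enumerate}
\item[(i)] The Torelli morphism is finite and surjective from $\mathcal M_3$ onto the open locus of indecomposable polarisations in $\mathcal A_3$; see \cite{OU73}. In particular $\mathcal C^\circ$ is open in $\mathcal C$.
\item[(ii)] Let $X$ be a $p$-divisible group with isomorphic geometric fibres over an integral $k$-variety. For every $m$, the group scheme $X[p^m]$ becomes constant after a finite surjective base change. Also, for $m$ large, every automorphism of $A[p^m]$ agrees on $A[p]$ with an automorphism of $A[p^\infty]$. Both facts are in \cite[\S1]{Oor04}.
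\item[(iii)] The leaf $\mathcal C$ is irreducible \cite{CO11}, and the prime-to-$p$ Hecke orbit of $A$ is Zariski dense in it \cite{DvH}. Every point $A'$ of this orbit admits an isogeny $A'\to A$ of degree prime to $p$ that respects the polarisations up to an integer factor.
\end{enumerate}

\begin{theorem}\label{thm: dense}
Let $\Sigma\subset\mathcal C^\circ(k)$ be Zariski dense. Then $\theta(D,\rho,\varepsilon)$ takes infinitely many values as $D$ runs through the curves with Jacobian in $\Sigma$ and $(\rho,\varepsilon)$ through their markings.
\end{theorem}

\begin{proof}
Take $m$ as in (ii). By (i) and (ii), there is an integral variety, finite and surjective over $\mathcal C^\circ$, over which the universal abelian scheme is the Jacobian of a smooth family of curves and its $p^m$-torsion is constant. Pass to a smooth alteration, and then to an \'etale covering over which the family has a section. We obtain a smooth $k$-scheme $Y$ of finite type that surjects onto $\mathcal C^\circ$, a curve $\mathcal D\to Y$, and an isomorphism
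\[
\psi\colon J[p^m]\xrightarrow{\ \sim\ }A[p^m]\times Y .
\]
Every connected component of $Y$ is dominant and generically finite over $\mathcal C^\circ$. So the preimage of $\Sigma$ is dense in each of them.

By the choice of $m$, for every $y\in Y(k)$ the restriction of $\psi_y$ to $J_y[p]$ extends to an isomorphism of $p$-divisible groups. Hence the markings of $J_y$ are exactly the pairs $(\rho\psi_y,\varepsilon\psi_y)$, where $(\rho,\varepsilon)$ is a marking of $A$.

Fix a marking $(\rho,\varepsilon)$ of $A$. Push out the torsor $[p]\colon J\to J$ along $\rho\psi$, and restrict it to $\mathcal D$ by the Abel--Jacobi map. Its liftings to $\mathcal G$ form a gerbe $b$ on $\mathcal D\times\A^1$ that is trivial at $t=0$. Lemma \ref{lem: local triviality} gives a class $\Theta=(\varepsilon\psi)(\tau(b))$ on $Y\times\A^1$ with
\[
\Theta_y=\theta(\mathcal D_y,\rho\psi_y,\varepsilon\psi_y)\qquad\text{for all }y\in Y(k).
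\]

If the theorem were false, Lemma \ref{lem: AS} would show that $\Theta_y$ is constant on each component of $Y$. There are finitely many components and finitely many markings of $A$. So $\theta$ would take finitely many values on all marked curves with Jacobian in $\mathcal C^\circ$. This contradicts Proposition \ref{prop: pencil values} and Lemma \ref{lem: pencil}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: intro2}]
The open set $\mathcal C^\circ$ is non-empty by Proposition \ref{prop: pencil values} and Lemma \ref{lem: pencil}(2). If $c(D)$ is divisible by $p$, then \eqref{eq: Ceresa}, applied to the identity of $J$, shows that $\theta(D,\rho,\varepsilon)=0$ for all markings. By Theorem \ref{thm: dense}, the Jacobians of such curves are not dense in the irreducible variety $\mathcal C^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: intro1}]
We start with (1)$\Rightarrow$(2). After an isogeny of degree prime to $p$, we may assume that $A$ is principally polarised. Let $\Sigma$ be the intersection of its prime-to-$p$ Hecke orbit with $\mathcal C^\circ$. It is dense by (iii). For each curve $D$ with Jacobian in $\Sigma$, choose an isogeny $\phi_D\colon J\to A$ as in (iii). By Theorem \ref{thm: dense} and \eqref{eq: Ceresa}, one of the finitely many maps $\theta_{\rho,\varepsilon}$ takes infinitely many values on the cycles $\phi_{D*}c(D)$. So these cycles span an infinite subgroup of $\CH^2(A)/p$.

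For the other implications, recall that numerically trivial one-cycles on an abelian threefold over $k$ are torsion \cite{Sou84}. Thus $\CH^2(A)=P\oplus\Z^r$ with $P$ torsion. The group $P$ consists exactly of the homologically trivial cycles, and $\Griff^2(A)$ is its quotient by a divisible subgroup. If a torsion abelian group has finite $p$-torsion, its $p$-primary part is the sum of a finite group and finitely many copies of $\Q_p/\Z_p$. All its quotients then have finite $p$-torsion and are finite modulo $p$. Since $\Griff^2(A)/p=P/p$, this gives (2)$\Rightarrow$(4)$\Rightarrow$(3).

The implication (3)$\Rightarrow$(1) is the known finiteness theorem. If the $p$-rank is at least two, then $A$ is Hodge--Witt \cite{Ill83}, so $H^1(A,\nu(2))$ is finite. This group surjects onto the $p$-torsion of $\varinjlim_nH^1(A,W_n\Omega^2_{\log})$, which contains $\CH^2(A)[p]$ by \cite[Chapitre III]{GS88}.
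\end{proof}

\begin{corollary}\label{cor: any field}
Let $K$ be an algebraically closed field of odd characteristic $p$. Let $A$ be an abelian threefold of $p$-rank one over $K$, with a polarisation of degree prime to $p$. Then $\CH^2(A)/p$ is infinite.
\end{corollary}

\begin{proof}
We may assume that $A$ has a principal polarisation $\lambda$. Spread $(A,\lambda)$ out over a smooth $k$-algebra $R\subset K$ so that all fibres have $p$-rank one, and let $K_0\subset K$ be the algebraic closure of its fraction field. Since $k[[s]]$ has infinite transcendence degree over $k$, there is a $k$-embedding $R\subset k[[s]]$. Let $A_0$ be the special fibre over $k[[s]]$.

Consider the isogenies $\phi_D\colon J\to A_0$ used in the proof of Theorem \ref{thm: intro1}. The pullback of $\lambda$ along $\phi_D$ is $n$ times the principal polarisation of $J$, for some $n$ prime to $p$. Being \'etale, $\phi_D$ lifts over $k[[s]]$. On the lift, the kernel of the pullback of $\lambda$ is \'etale and so equals the $n$-torsion. Hence the principal polarisation lifts as well. By (i), the curve $D$ then lifts after a finite extension of $k[[s]]$.

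The geometric generic fibres of these curves and isogenies are defined over $K_0$. The resulting classes in $\CH^2(A_{K_0})/p$ specialise to the classes $\phi_{D*}c(D)$ under the specialisation homomorphism of \cite[\S20.3]{Ful98}. So they span an infinite group. Finally, $\CH^2(A_{K_0})/p\to\CH^2(A)/p$ is injective, as one sees by spreading out a relation and specialising it to a $K_0$-point.
\end{proof}

\end{document}
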